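\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{conj}[theorem]{Conjecture}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\def\F{\mathbf F}\def\Q{\mathbf Q}\def\Z{\mathbf Z}\def\B{\mathbf B}
\def\CO{\mathcal O}\def\CB{\mathcal B}\def\CA{\mathcal A}\def\CX{\mathcal X}
\def\CL{\mathcal L}\def\fo{\mathfrak o}\def\fm{\mathfrak m}
\def\fS{\mathfrak S}\def\fF{\mathfrak F}\def\eps{\varepsilon}
\def\GL{\mathrm{GL}}\def\SL{\mathrm{SL}}\def\Sp{\mathrm{Sp}}\def\GSp{\mathrm{GSp}}
\def\Gal{\mathrm{Gal}}\def\ad{\mathrm{ad}}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Ind}{Ind}

\begin{document}

\title{Finiteness of Galois deformation rings over number fields\\
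{\small (Conjectures of de Jong and of Fontaine and Mazur)}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $F$ be any number field and $p$ an odd prime. We prove an analog over $F$ of de Jong's conjecture on arithmetic fundamental groups. A finitely ramified Galois representation over $\F[[t]]$, with $\F$ finite of characteristic $p$, has finite image if at the places above $p$ it lies on potentially semistable deformation rings, for instance if it is unramified there. Hence global deformation rings of fixed Hodge and inertial type are finite over $\Z_p$. We deduce the finiteness conjecture of Fontaine and Mazur for a fixed coefficient field. The dimension and the residual representation are arbitrary, and no self-duality, regularity or parity condition is imposed.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $F$ be a number field, $p$ an odd prime, and $S$ a finite set of places containing those above $p$ and $\infty$. Write $G_{F,S}$ for the Galois group of the maximal extension unramified outside $S$. Throughout, $E$ is a finite extension of $\Q_p$ with ring of integers $\CO$, uniformizer $\varpi$ and residue field $\F$. We put $\fo=\F[[t]]$. All representations are continuous. Our subject is the following conjecture.

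\begin{conj}[{\cite{FM}}, \S3]\label{FMconj}
Fix $n$, $h$ and $E$. Up to isomorphism there are only finitely many semisimple representations $G_{F,S}\to\GL_n(E)$ which are de Rham at all $v\mid p$ with Hodge--Tate weights in $[-h,h]$.
\end{conj}

\begin{remark}
The argument of Faltings \cite{Fa} gives finiteness once each Frobenius trace is confined to a finite set. For a general de Rham representation these traces are not even known to be algebraic.
\end{remark}

Over a function field of characteristic different from $p$, such finiteness is governed by a statement in characteristic $p$. De Jong \cite{dJ} conjectured that every representation over $\fo$ of the fundamental group of a curve over a finite field has finite geometric monodromy. He showed that this amounts to the finiteness of deformation rings over $\Z_p$. B\"ockle and Khare \cite{BK} proved many cases by combining base change with Taylor--Wiles systems, and Gaitsgory \cite{Ga} treated all odd $p$ geometrically.

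Over a number field a condition at $p$ is needed, as Hida families show. We call a representation over $\fo$ of the Galois group of a $p$-adic field \emph{bounded} if its restriction to some open subgroup is a point of one of Kisin's semistable lifting rings \cite{Ki3}. Representations with finite image on inertia are bounded.

\subsection{Results}

\begin{theorem}\label{main}
Let $\rho:G_{F,S}\to\GL_n(\F[[t]])$ be bounded at every $v\mid p$. Then $\rho$ has finite image.
\end{theorem}

\begin{theorem}\label{FMthm}
{\rm(a)} Fix $h$, finite extensions $L_v/F_v$ for $v\mid p$, and a semisimple $\bar\rho:G_{F,S}\to\GL_n(\overline\F_p)$. Up to isomorphism, only finitely many semisimple $\rho:G_{F,S}\to\GL_n(\overline\Q_p)$ with reduction $\bar\rho$ become semistable over each $L_v$ with weights in $[-h,h]$.

{\rm(b)} Conjecture~\ref{FMconj} holds for every odd $p$.
\end{theorem}

In particular $F$ has only countably many semisimple geometric $p$-adic representations. The next two statements correspond to the finiteness theorem of \cite{BK}.

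\begin{cor}\label{corR}
Let $\bar\rho:G_{F,S}\to\GL_n(\F)$ be absolutely irreducible. For each $v\mid p$ choose a potentially semistable lifting ring, of any Hodge type and inertial type. The quotient $R$ of the universal deformation ring cut out by these conditions is finite over $\Z_p$.
\end{cor}

\begin{cor}\label{corB}
Let $G$ be the Galois group of the maximal extension of $F$ unramified outside a finite set of places not dividing $p$. Every universal pseudodeformation ring of $G$ over $\CO$ is finite over $\Z_p$. Consequently the following are equivalent:
\begin{itemize}
\item[(i)] all representations of $G$ over $\overline\Q_p$ have finite image (the unramified conjecture of \cite{FM});
\item[(ii)] all representations of $G$ over complete Noetherian local rings with finite residue field of characteristic $p$ have finite image (Boston's conjecture \cite{Bos}).
\end{itemize}
\end{cor}

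\begin{proof}[Proof of the corollaries]
The rings in question are topologically generated by coefficients of characteristic polynomials \cite{Car,Ch}. If one of them were infinite modulo $\varpi$, it would have a one-dimensional quotient domain of characteristic $p$. This would give a representation over a finite extension of $\fo$, bounded above $p$ and with non-constant characteristic polynomials, against Theorem~\ref{main}.

Assume (i), and let $\rho$ be as in (ii). Modulo a minimal prime, the pseudocharacter of $\rho$ takes values in a finite field or in a finite extension of $\Q_p$. So an open subgroup acts unipotently modulo every minimal prime, and has solvable image. By class field theory all open subgroups of $G$ have finite abelianization. Hence the image is finite. The converse is trivial.
\end{proof}

\subsection{On the proof, the hypotheses and related work}

\noindent{\bf On the proof of Theorem~\ref{main}:}
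Suppose $\rho$ has infinite image. Tensor operations turn it into a non-constant, irreducible, conjugate self-dual representation $s_x$ over $\fo$ of the Galois group of a CM field. We have no control over $s_x$ modulo $t$, so we work modulo $t^N$, where $N$ depends only on the image of $s_x$. The ring $\fo/t^N$ is a quotient of a highly ramified ring of $p$-adic integers. A Dwork family of degree divisible by a large power of $p$ then provides, after base change, an automorphic representation $s_y$ congruent to $s_x$ modulo $t^N$.

The main point is that this is impossible (Theorem~\ref{rigid}). Allowing ramification at auxiliary primes, we join $s_x$ and $s_y$ by a family over a domain. A patched module of automorphic forms is supported on the whole family. So $s_x$ occurs in a space of automorphic forms of finite rank, and must be constant.

Frobenius may be trivial modulo $t$ at the auxiliary primes, so the usual local condition is unavailable. We ask instead that a generator of inertia be a polynomial in Frobenius. The coefficients of these polynomials replace the diamond operators as patching variables. This gives a finitely generated patched module with no residual hypothesis.

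To match $s_x$ and $s_y$ above $p$ we need to know that crystalline representations are potentially diagonalizable. This was asked in \cite{BGGT}; see \cite{BLL} for the cases in the literature. We give a proof in Section~\ref{secPD}.

\medskip
\noindent{\bf Remarks on the hypotheses:}
1. We use $p\ne2$ in many places and prove nothing for $p=2$.

2. The strongest conjecture in \cite[\S3]{FM} asks for Theorem~\ref{FMthm}(a) without fixing $\bar\rho$. What remains of it is the finiteness of the set of residual representations that occur; compare \cite{Ta}.

3. We do not prove (i) of Corollary~\ref{corB}. Nor do we address B\"ockle's version of de Jong's conjecture for even representations \cite{Bo}.

\medskip
\noindent{\bf Comparison to other works:}
The closest result is that of Allen and Calegari \cite{AC}. They prove the finiteness of unramified deformation rings over totally real fields under large image hypotheses on $\bar\rho$. From them we take the device of tensoring an orthogonal representation with an odd two-dimensional one. See also \cite{Luo} on Boston's conjecture for $\GL_2$, and \cite{EGPZ} on deformations of two-dimensional representations in arbitrary regular weight. Our comparison of different weights modulo $p$ rests on \cite{EG}. The second tensor product, with an induced representation, is Harris's trick in the form used in \cite{BGGT}.

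That a sufficiently deep congruence can replace residual hypotheses, by way of Hensel's lemma, is due to Thorne \cite{Th}, who treats two-dimensional representations in characteristic zero; see also \cite{DT}. Lifting with a bounded loss of precision occurs in \cite{FKP}. One-dimensional primes of characteristic $p$ are central in \cite{SW}, and pseudodeformations are patched near a characteristic zero point in \cite{Pan,NT}. The degeneration of an Iwahori--Hecke algebra to a group algebra is exploited in \cite{KT}.

\section{Local representations}

In this section $L$ is a finite extension of $\Q_p$, and $\eps$ denotes the cyclotomic character. Semistable and crystalline lifting rings are the reduced $\CO$-flat rings of \cite{Ki3}, of a fixed Hodge type. The crystalline ones have regular generic fibre.

We enlarge $\CO$ freely, so that irreducible components are geometrically integral. Completed tensor products of components are then domains \cite[Lem.~3.3]{BGHT}. For the trivial residual representation, a change of basis preserves each component \cite[Lem.~1.2.2]{BGGT}.

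Two representations, each over $\CO$ or $\fo$, are \emph{linked} if on some open subgroup they have trivial reduction and lie on a common irreducible component of a semistable lifting ring. This persists on smaller open subgroups.

\subsection{Bounded representations}

Let $\CX$ be the stack of projective \'etale $(\varphi,\Gamma)$-modules of rank $n$ for $L$. Its points over finite rings are representations of $G_L$. We use the following results of \cite{EG}.
\begin{itemize}
\item[(E1)] $\CX_{\rm red}$ is an algebraic stack of finite type over $\F_p$, in which the successive extensions of characters are dense (Thm.~6.5.1).
\item[(E2)] For each Hodge type there are closed semistable and crystalline substacks with algebraic special fibres. In universal lifting rings they cut out Kisin's quotients (\S4.8).
\item[(E3)] Let $\bar\rho$ be upper triangular with diagonal $\bar\chi_1,\dots,\bar\chi_n$. Let $\chi_i$ be crystalline lifts such that all weights of $\chi_i/\chi_{i+1}$ have the sign of the weight of $\eps$ and absolute value at least $2$. Then $\bar\rho$ has a crystalline lift with the Hodge type of $\bigoplus\chi_i$ (Thm.~6.3.2 and induction on $n$).
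\end{itemize}

Call $\rho:G_L\to\GL_n(\fo)$ \emph{effective} if its reductions modulo $t^j$ come from a point $\mathrm{Spec}\,\fo\to\CX$. Since $\fo$ is reduced and formal objects of algebraic stacks algebraize, it is equivalent that all these reductions lie in $\CX_{\rm red}$.

\begin{lemma}\label{bounded}
{\rm(a)} An $\fo$-point of a semistable lifting ring is effective.

{\rm(b)} Given $C$, every effective $\rho$ is a point of a crystalline lifting ring whose weights, at each embedding, differ pairwise by at least $C$.

{\rm(c)} Boundedness is preserved by sums, tensor products, duals, finite extensions of $\fo$, changes of lattice and torsion-free subquotients. A bounded character has finite image on inertia.
\end{lemma}

\begin{proof}
Part (a) follows from (E2).

For (b), note that mod $p$ characters have finitely many restrictions to inertia. By (E3), finitely many Hodge types with gaps at least $C$ suffice to lift all successive extensions of characters. By (E1) their crystalline stacks cover $\CX_{\rm red}$. As $\fo$ is a domain, $\mathrm{Spec}\,\fo\to\CX$ factors through one of them.

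Thus bounded means effective on an open subgroup. The first four operations in (c) exist for $(\varphi,\Gamma)$-modules. Let $D$ be the $(\varphi,\Gamma)$-module of an effective lattice $V$. Its base ring is a product of principal ideal domains of the form $\F'[[t,T]][1/T]$. A stable lattice between $V$ and $t^jV$ defines an \'etale submodule of $D/t^j$. The preimage of this submodule in $D$ is projective and \'etale, so that lattice is effective too.

Let $V_1\subset V$ be stable and saturated. Modulo $t^j$, the lattice $V_1+t^jV$ is isomorphic to $V_1\oplus V/V_1$. Hence $V_1\oplus V/V_1$ is effective. Its automorphism $(1,-1)$ algebraizes, so both summands are effective. Finally, inertia acts by a constant character on a semistable lifting ring of rank one.
\end{proof}

\subsection{Connecting to sums of characters}\label{secPD}

\begin{prop}\label{PD}
Let $\rho:G_L\to\GL_n(\CO)$ be crystalline. On some open subgroup, $\rho$ lies on the same component of the crystalline lifting ring as a sum of characters.
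\end{prop}

Following the method of \cite{Ki4}, we first connect Kisin modules. We ignore the condition that they come from crystalline representations. That condition is then restored, over a large extension of $L$, by a small perturbation.

\begin{proof}
After twisting and enlarging $L$, we may assume that $\bar\rho$ is trivial and that the weights $\mu_\tau\in\Z^n$, for $\tau:L\to E$, have entries in $[0,h]$ with $h\ge1$. Let $\pi$ be a uniformizer of $L$, with Eisenstein polynomial $\mathsf E(u)\in\fS=W(\kappa)[[u]]$, where $\kappa$ is the residue field. Then $\fS_\CO=\prod_\sigma\CO[[u]]$, with $\sigma$ running over the embeddings $\kappa\to\F$. Say that $A\in M_n(\fS_\CO)$ has \emph{type} $\mu$ if $\mathsf E^hA^{-1}$ is integral and the elementary divisors of $A$ at $u=\tau(\pi)$ are given by $\mu_\tau$. Put $\Phi=A(0)$ and
\[
Q=\lim_j\;A\varphi(A)\cdots\varphi^j(A)\,\bigl(\Phi\varphi(\Phi)\cdots\varphi^j(\Phi)\bigr)^{-1}.
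\]
This converges on $|u|<1$ and satisfies $A\varphi(Q)=Q\Phi$. Since $Q(0)=1$, this equation shows that $\varphi(Q)$ is invertible on $|u|<|\pi|^{1/p}$.

Put $z=u-\pi$, and let $\Xi(A)$ be the $(L\otimes E)[[z]]$-lattice spanned by the rows of $Q$. Call $A$ \emph{rational} if $\Xi(A)$ is spanned by the rows of $z^\mu\gamma$ for some $\gamma\in\GL_n(L\otimes E)$. Such a pair $(\Phi,\gamma)$ defines a filtered $\varphi$-module $D(\Phi,\gamma)$, for which this row lattice is the lattice of filtration-preserving linear forms. Let $A_1$ be the Frobenius matrix of the Kisin module of $\rho$, in the contravariant convention. By \cite[\S1.2]{Ki2}, it is rational of type $\mu$ and gives the filtered $\varphi$-module of $\rho$.

\smallskip
\emph{Step 1: degeneration modulo $\varpi$.}
As $\bar\rho$ is trivial, $\bar A_1=g^{-1}\varphi(g)$ with $g\in\GL_n((\kappa\otimes\F)((u)))$. After a change of basis, $g$ is upper triangular. Let $g_s$ have entries $s^{j-i}g_{ij}$, where $s$ is a variable fixed by $\varphi$, and put $\bar A_s=g_s^{-1}\varphi(g_s)$. For $s\neq0$ this is a conjugate of $\bar A_1$. For $s=0$ it is diagonal; let $a_\sigma\in\Z^n$ be the valuations of its diagonal entries.

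The divisibility of the principal minors of $A_1$ shows that $a_\sigma$ lies in the sum, over the $\tau$ above $\sigma$, of the convex hulls of the orbits $S_n\mu_\tau$. Write it as a sum of rational convex combinations, with common denominator $e$. Replace $L$ by $L(\pi^{1/e})$ and $A_1(u)$ by $A_1(u^e)$. Then $Q$ becomes $Q(u^e)$, so $A_1$ is still rational and still gives the filtered module of $\rho$. Now $a_\sigma=\sum_{\tau\mid\sigma}w_\tau\mu_\tau$ for suitable permutations $w_\tau$. Hence $\bar A_0$ lifts to a diagonal matrix $A_0$ of type $\mu$. It is rational, and its filtered module is a sum of lines.

\smallskip
\emph{Step 2: a connected family.}
Consider the $\CO$-scheme of lattices $\mathcal M$ between $\fS^n$ and $\mathsf E^h\fS^n$. The closure in it of the characteristic zero locus of type $\mu$ is normal, with reduced special fibre \cite{Le}. Over this closure let $\mathcal Z$ be the smooth scheme of $n$-tuples generating $\mathcal M/\mathsf E^{h+1}\fS^n$ over $\fS$. The columns of $\bar A_s$ define a map $\mathbf A^1_\F\to\mathcal Z$.

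Complete $\mathcal Z\times\mathbf A^1_\CO$ along the graph of this map. We get a normal domain $\mathfrak R$ with an ideal of definition $\mathfrak J$ such that $\mathfrak R/\mathfrak J=\F[s]$. The matrices $A_0,A_1$ give $\CO$-points $y_0,y_1$ of $\mathfrak R$. Lift the universal tuple to a matrix $A$ over $\fS_{\mathfrak R}$. By adding $\mathsf E^{h+1}$ times a suitable matrix over $\fS_\CO[s]$ to its polynomial representative, we arrange that
\[
A\equiv\bar A_s \bmod\mathfrak J,\qquad A(y_0)=A_0,\qquad A(y_1)=A_1 .
\]
By Nakayama's lemma $\mathsf E^hA^{-1}$ is integral, so $\Phi$ and $Q$ are defined for this family.

The rigid generic fibre of $\mathfrak R$ is normal and connected, and so is each of its non-empty Zariski open subsets \cite[7.3.5]{dJ2}, \cite{Con}. On the open locus of type $\mu$, the lattice $\Xi(A)$ defines a map to the variety of lattices of type $\mu$. That variety is the quotient of $\GL_n((L\otimes E)[z]/z^h)$ by the unit group of a finite-dimensional algebra. So the quotient map has a section near any two points, with prescribed values at those points.

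We therefore find an analytic function $f$, non-zero at $y_0$ and $y_1$, such that on $\{f\ne0\}$ the lattice $\Xi(A)$ is spanned by the rows of $z^\mu\gamma(z)$, where
\[
\gamma(z)=\sum_{j<h}\gamma_jz^j,\qquad\gamma_0\text{ is invertible},\qquad\gamma_j(y_0)=\gamma_j(y_1)=0\ \text{ for }j>0 .
\]
The space $\{f\neq0\}$ is connected and is an increasing union of affinoids. Hence $y_0$ and $y_1$ lie in one connected normal affinoid $\mathrm{Sp}\,\CA$.

\smallskip
\emph{Step 3: periods.}
Embed $\fS$ in $A_{\rm inf}$ by $u\mapsto[\pi^\flat]$. Let $W_j^+$ be the $u$-adic completion of $A_{\rm inf}\otimes_{\Z_p}\mathfrak R/\mathfrak J^j$, and put $W_j=W_j^+[1/u]$. The $\mathfrak J$-adic graded pieces of $W_j$ are spaces of null sequences in $\mathbf C_p^\flat$, on which $\varphi$ acts coordinatewise. So $\varphi-1$ is surjective on them. Starting from $g_s$, we obtain compatible $P\in\GL_n(W_j)$ with $\varphi(P)=PA$.

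A solution of $\varphi(X)=XA'$ or of $\varphi(X)=A'X$, with $A'$ over $W_j^+$, has entries in $W_j^+$. To see this, compare sup norms in the first graded piece where integrality would fail. Let $\mathfrak t=\varphi^{-1}([\epsilon]-1)$, with $\epsilon$ the usual system of roots of unity. Then $\varphi(\mathfrak t)/\mathfrak t$ generates $\mathsf EA_{\rm inf}$. It follows that both $P$ and $\mathfrak t^hP^{-1}$ are integral.

Fix a rational $r$ with $1/p<r<1$. Let $\B$ be the Fargues--Fontaine Banach algebra of the annulus $|\pi|^{pr}\le|u|\le|\pi|^r$, and $\B'$ that of the circle $|u|=|\pi|^r$. The element $\mathfrak t$ is a unit of $\B$. By \cite{FF} we have $\B/\mathsf E^h=B^+_{\rm dR}/\mathsf E^h$ and an exact sequence
\begin{equation}\label{fund}
0\to\Q_p\to\B\xrightarrow{\ \varphi-1\ }\B'\to0 .
\end{equation}
Exact sequences of $\Q_p$-Banach spaces split. So both statements survive the completed tensor product with $\CA$, which we denote by a subscript. The matrix $\Omega=PQ\in M_n(\B_\CA)$ satisfies $\varphi(\Omega)=\Omega\Phi$. Its row lattice contains $\mathsf E^h\B_\CA^n$, and modulo $\mathsf E^h$ it is spanned by the rows of $z^\mu\gamma(z)$. Here now $z=[\pi^\flat]-\pi$.

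\smallskip
\emph{Step 4: perturbation.}
The field $\overline L$ is dense in $B_{\rm dR}^+/\mathsf E^h$ \cite{Co}. Let $\beta\in\overline L$ approach $z$. Then $\beta\to0$ in $\mathbf C_p$, so $\gamma(\beta)\in\GL_n(L(\beta)\otimes\CA)$. Moreover $\gamma(z)^{-1}\gamma(\beta)$ lifts to a matrix $\eta\in\GL_n(\B_\CA)$ which tends to $1$. Hence $\varphi(\Omega\eta)\Phi^{-1}(\Omega\eta)^{-1}$ tends to $1$ in $\GL_n(\B'_\CA)$. For $\beta$ close enough to $z$, successive approximation using \eqref{fund} writes this matrix as $\varphi(Y)^{-1}Y$ with $Y\in\GL_n(\B_\CA)$.

Put $\Omega'=Y\Omega\eta$. Then $\varphi(\Omega')=\Omega'\Phi$. The row lattice of $\Omega'$ is the one defined by $z^\mu\gamma(\beta)$, which is stable under $G_{L(\beta)}$. For $\sigma\in G_{L(\beta)}$ the matrix $\sigma(\Omega')\Omega'^{-1}$ therefore lies in $\GL_n(\B_\CA)^{\varphi=1}=\GL_n(\CA)$. Its transpose defines a representation $\rho':G_{L(\beta)}\to\GL_n(\CA)$.

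At a classical point, the rows of $\Omega'$ trivialize the bundle on the Fargues--Fontaine curve attached to the dual of $D(\Phi,\gamma(\beta))$. By \cite[Ch.~10]{FF}, $\rho'$ is there the crystalline representation with this filtered module. At $y_1$ it is $\rho$, and at $y_0$ it is a sum of characters, both up to conjugation over $E$.

On an open subgroup, $\rho'$ takes values in $1+pM_n(\CA^\circ)$. As $\CA$ is a domain, it then factors through a single component of the crystalline lifting ring. Conjugation over $E$ does not affect the conclusion \cite[Lem.~1.4.1]{BGGT}.
\end{proof}

\begin{cor}\label{link}
Let $\rho$ be bounded of dimension $n$. There are crystalline characters $\chi_1,\dots,\chi_n$ of an open subgroup, whose weights at each embedding differ pairwise by at least $n$, with the following property. Whenever $\theta_i$ is a de Rham character with the same labelled weights as $\chi_i$, the representations $\rho$ and $\bigoplus\theta_i$ are linked.
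\end{cor}

\begin{proof}
Apply Proposition~\ref{PD} to a characteristic zero point of a component given by Lemma~\ref{bounded}(b). On a small open subgroup, $\theta_i/\chi_i$ is unramified with trivial reduction. So $\bigoplus\theta_i$ and $\bigoplus\chi_i$ lie in one family of unramified twists. Finally, a characteristic zero point lies on only one crystalline component.
\end{proof}

\section{Galois cohomology}

Let $K$ be an imaginary CM field with maximal totally real subfield $K^+$. Suppose that $K\not\subset K^+(\zeta_{p^\infty})$ and that every $v\mid p$ of $K^+$ splits in $K$. For a split place $v$ we choose a place of $K$ above it and regard $G_v$ as a subgroup of $G_K$. Put $G_\infty=G_{K(\zeta_{p^\infty})}$.

Let $d$ be even, and let $\mathcal G_d=(\GL_d\times\GL_1)\rtimes\Z/2$ be the group of \cite[\S2.1]{CHT}. A \emph{polarized representation} is a finitely ramified $s:G_{K^+}\to\mathcal G_d$ with multiplier $\eps^{1-d}$ and $s^{-1}(\mathcal G_d^0)=G_K$. Equivalently, it is a representation of $G_K$ with a perfect symmetric pairing such that
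\[
\langle s(g)v,\,s(\iota g\iota)w\rangle=\eps(g)^{1-d}\langle v,w\rangle ,
\]
where $\iota$ is a complex conjugation. For $g\in G_K$ we view $s(g)$ as an element of $\GL_d$. Elements outside $G_K$ act by $-1$ on the scalars of $\ad\,s=M_d$.

\begin{assumption}\label{ass}
We are given polarized representations $s_x$ over $\fo$ and $s_y$ over $\CO$, an integer $a\ge0$, and $t_0\in\varpi\CO$. With $N=16a+2$:
\begin{itemize}
\item[(a)] the $\fo$-span of $s_x(G_\infty)$ contains $t^aM_d(\fo)$;
\item[(b)] $p\in t_0^{N+1}\CO$, and the map $\fo/t^N\to\CO/t_0^N$, $t\mapsto t_0$, carries $s_x$ to $s_y$;
\item[(c)] $s_y|_{G_K}$ is attached to a regular algebraic, conjugate self-dual, cuspidal automorphic representation of $\GL_d$;
\item[(d)] the $\sigma$ for which $s_y(\sigma)$ has distinct eigenvalues are dense in $G_\infty$;
\item[(e)] $s_y$ has finite image on inertia at all $v\nmid p$;
\item[(f)] $s_x$ and $s_y$ are linked at all $v\mid p$.
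\end{itemize}
\end{assumption}

This assumption is in force up to the end of Section~\ref{secTW}. By (a), (b) and Nakayama's lemma, $s_y|_{G_\infty}$ is absolutely irreducible. Put
\[
c=4a,\qquad b=2c+1,\qquad \ad_b=\ad\,s_x/t^b,
\]
so that $N-1=b+2c$.

\subsection{Removing local ramification}

We shall repeatedly use the following Frattini argument. A finitely generated, virtually pro-$p$ group has a finite quotient onto which no proper closed subgroup surjects. This applies to the image of a finitely ramified Galois representation. So a base change which is linearly disjoint from a suitable finite extension does not change the image.

\begin{lemma}\label{base}
After a solvable totally real base change preserving Assumption~\ref{ass}, the degree $[K^+:\Q]$ is even, $s_x$ and $s_y$ are unramified outside $p$, and there exist:
\begin{itemize}
\item[(i)] a complete Noetherian local $\CO[[t]]$-algebra $\CB$ with residue field $\F$, which is a domain and satisfies $p\in t^N\CB$;
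\item[(ii)] local $\CO$-algebra maps $x:\CB\to\fo$ and $y:\CB\to\CO$ with $x(t)=t$ and $y(t)=t_0$;
\item[(iii)] for each $v\mid p$, a point $s_v:G_v\to1+t^NM_d(\CB)$ of a semistable lifting ring which specializes to $s_x$ under $x$ and to $s_y$ under $y$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $C$ be the completed tensor product of the components provided by (f). It is a domain with maps $x:C\to\fo$ and $y:C\to\CO$. Choose $j$ so that $\mathfrak a=(p,\fm_C^j)$ maps into $t^{N+1}\fo$ and into $t_0^{N+1}\CO$. Consider the graded ring
\[
C'=C[t,\,t^{-N}\mathfrak a]\subset C[t,t^{-1}].
\]
Let $\fm'$ be its maximal ideal generated by $\fm_C$ and the elements of non-zero degree. Let $\CB$ be the completion at $\fm'$. The maps $x,y$ extend as in (ii).

The normalization of $C'$ is graded. Its part of degree zero is the normalization of $C$, which is local. A prime above $\fm'$ is graded and maximal, so it contains all elements of non-zero degree. There is therefore only one such prime. Thus $C'_{\fm'}$ is an excellent unibranch domain, and its completion $\CB$ is a domain.

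At $v\nmid p$, an open subgroup of inertia acts unipotently in $s_x$ through its tame quotient, by Grothendieck's argument. In characteristic $p$ this forces the image of inertia to be finite. By \cite[Lem.~4.1.2]{CHT} we can now choose a solvable base change of even degree which preserves the image of $(s_x,s_y,\eps)$, kills inertia outside $p$, and makes the local families over $C$ defined and trivial modulo $\mathfrak a$. Solvable base change preserves (c).

The new decomposition groups above $p$ are conjugates, by elements $g\in G_K$, of subgroups of the old ones. The map $(x,y):\CB\to\fo\times_\F\CO$ is onto. So we may conjugate the local families by matrices over $\CB$ lifting $(s_x(g),s_y(g))$, and this gives (iii).
\end{proof}

From now on $S$ consists of the places of $K^+$ above $p$ and $\infty$, and $G_S=G_{K^+,S}$.

\subsection{On auxiliary primes}\label{secaux}

Fix a generator of $\Z_p(1)$. For $\sigma\in G_\infty$ and a cocycle $\psi$ with values in $\ad\,s(1)$, put
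\[
\lambda_\sigma(\psi)=\tr\bigl(\psi(\sigma)s(\sigma)\bigr).
\]
This depends only on the class of $\psi$. The next lemma is a quantitative form of the fact that an irreducible representation is determined by its trace.

\begin{lemma}\label{carayol}
If $\psi\in H^1(G_S,\ad_b(1))$ satisfies $\lambda_\sigma(\psi)=0$ for all $\sigma\in G_\infty$, then $t^c\psi=0$.
\end{lemma}

\begin{proof}
The map $\sigma\mapsto\psi(\sigma)s_x(\sigma)$ extends to a derivation $D:\fo[G_\infty]\to M_d(\fo/t^b)$ of trace zero. If $s_x(u)=0$, then $\tr(D(u)s_x(w))=\tr D(uw)=0$ for all $w$. By (a) this gives $t^aD(u)=0$. So $D'=t^aD$ is a derivation of the order $s_x(\fo[G_\infty])$.

This order contains the elements $e_{ij}$ obtained by multiplying the matrix units by $t^a$. Put $X=\sum_iD'(e_{i1})e_{1i}$. For $u$ in the order we have $\sum_iue_{i1}\otimes e_{1i}=\sum_ie_{i1}\otimes e_{1i}u$. Applying $D'$ to the first factor and multiplying gives $t^{2a}D'(u)=Xu-uX$. Thus $t^{3a}\psi$ vanishes on $G_\infty$. As $p$ is odd, it also vanishes on $G_{K^+(\zeta_{p^\infty})}$.

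If $Y\in\ad_b$ is fixed by the latter group, then $t^aY$ is scalar by (a). It is then zero, because $K\not\subset K^+(\zeta_{p^\infty})$. Inflation--restriction now gives $t^{4a}\psi=0$.
\end{proof}

The group $H^1(G_S,\ad_b(1))$ is finite, and $\lambda_\sigma$ is locally constant in $\sigma$. By (d) we can choose $\sigma_1,\dots,\sigma_q\in G_\infty$ such that each $s_y(\sigma_i)$ has distinct eigenvalues and
\begin{equation}\label{kill}
t^c\text{ kills }\ \textstyle\bigcap_i\ker\lambda_{\sigma_i}\subset H^1(G_S,\ad_b(1)).
\end{equation}

For $k\geq1$ choose a set $Q_k$ of $q$ distinct places $v_{i,k}\notin S$, split in $K$ and of norm $\mathbf Nv_{i,k}\equiv1\bmod p^{2k}$. We require that suitable Frobenius elements $\phi_{i,k}$ tend to $\sigma_i$ in $G_S$ as $k\to\infty$. Let $\tau_{i,k}$ be an element of inertia at $v_{i,k}$ which maps to our generator of $\Z_p(1)$.

Let $\Gamma_k$ be the quotient of $G_{S\cup Q_k}$ in which the kernel of $(\bar s_x,\bar\eps)$ is replaced by its maximal pro-$p$ quotient. Define $\Gamma_0$ in the same way with $Q_0=\emptyset$. By class field theory the number of generators of $\Gamma_k$ is bounded. Choose a finitely generated free profinite group $\fF$ with surjections to all $\Gamma_k$, compatible with the maps to $\Gamma_0$.

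Pass to a subsequence so that, in each finite quotient of $\fF$, the image of $\ker(\fF\to\Gamma_k)$ is eventually constant. This defines a quotient $\Gamma$ of $\fF$. Its finite quotients are those finite quotients of $\fF$ which factor through $\Gamma_k$ for all large $k$.

After passing to a further subsequence, the $\phi_{i,k}$ and $\tau_{i,k}$ converge to elements $\phi_i,\tau_i\in\Gamma$. Likewise the maps $G_v\to\Gamma_k$ for $v\mid p$ converge to maps $G_v\to\Gamma$. Checking in finite quotients, we see that $\phi_i$ and $\tau_i$ commute, that $\phi_i$ maps to $\sigma_i$ in $\Gamma_0$, and that the $\tau_i$ normally generate $\ker(\Gamma\to\Gamma_0)$.

\subsection{A family through both representations}

Let $I=\ker x\cap\ker y$, so that $\CB/I=\fo\times_\F\CO$.

\begin{prop}\label{family}
There is a homomorphism $s_\CB:\Gamma\to\mathcal G_d(\CB)$ with multiplier $\eps^{1-d}$ which specializes to $s_x$ and $s_y$, is conjugate to $s_v$ on $G_v$ for $v\mid p$, and satisfies
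\[
s_\CB(\tau_i)=1+z_i\,s_\CB(\phi_i)\qquad\text{for some }z_i\in I .
\]
\end{prop}

\begin{proof}
Since $p\in t^N\CB$, the ring $\CB/t^{N-1}$ is an $\fo$-algebra and carries the representation $s_x$. The ring $\CB/I$ carries $(s_x,s_y)$. By (b), the two differ modulo $I$ by entries in $(0,t_0^N\CO)\subset t^{N-1}(\CB/I)$. As $\CB/I$ has no $t$-torsion, they glue to a representation $s^0$ of $G_S$ over $\CB/t^{N-1}I$. It agrees with $s_v$ on each $G_v$.

Fix a large $k$. A \emph{solution of level} $m$ is a polarized representation $s$ of $G_{S\cup Q_k}$ over $\CB/t^mI$ such that:
\begin{itemize}
\item $s\equiv s^0$ modulo $t^bI$;
\item for $v\mid p$, $s|_{G_v}$ is conjugate to $s_v$ by an element of $1+t^bM_d(I)$;
\item $s(\tau_{i,k})=1+z_is(\phi_{i,k})$ with $z_i\in t^bI$.
\end{itemize}
Thus $s^0$ is a solution of level $N-1$. We claim that for $N-1\le m\le k-b$ a solution of level $m$ yields one of level $m+1$.

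For $j\ge b$ put $J_j=t^jI/t^{j+b}I$. Division by $t^j$ identifies it with $I/t^bI$. This is a flat profinite $\fo/t^b$-module, hence a product of copies of $\fo/t^b$. Under these identifications, the natural map $J_{j+c}\to J_j$ is multiplication by $t^c$.

Define local conditions $\CL_v\subset H^1(G_v,\ad_b)$ as follows. For $v\mid p$ put $\CL_v=0$. For $v=v_{i,k}$ let $\CL_v$ consist of the classes $\xi$ for which $\xi(\tau_{i,k})$ is a multiple of $s_x(\phi_{i,k})$. Every multiple occurs, since $\mathbf Nv\equiv1\bmod p$. The annihilator of $\CL_v$ consists of the unramified classes $\psi$ with $\tr(\psi(\phi_{i,k})s_x(\phi_{i,k}))=0$. So for large $k$, the dual Selmer group is killed by $t^c$, by \eqref{kill}. By Poitou--Tate duality, $t^c$ then kills both
\begin{align*}
&\ker\Bigl(H^2(G_{S\cup Q_k},\ad_b)\to\textstyle\bigoplus_vH^2(G_v,\ad_b)\Bigr),\\
&\mathrm{coker}\Bigl(H^1(G_{S\cup Q_k},\ad_b)\to\textstyle\bigoplus_vH^1(G_v,\ad_b)/\CL_v\Bigr).
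\end{align*}
The same holds with coefficients in $\ad_b\otimes J_j$.

Let $s$ have level $m$. Its local restrictions lift to $\CB/t^{m+b}I$ with the required shape. Above $p$ we lift the conjugating matrix. At $v_{i,k}$ we lift $\Phi=s(\phi_{i,k})$ and send $\tau_{i,k}$ to $1+z_i\Phi$. The tame relation holds because $(1+z_i\Phi)^{p^k}\equiv1\bmod t^kI$.

The global obstruction, with coefficients in $\ad_b\otimes J_m$, is therefore locally trivial. It vanishes after the map $J_m\to J_{m-c}$. Hence $s\bmod t^{m-c}I$ has a lift $s'$ over $\CB/t^{m-c+b}I$.

The lift $s'$ differs from the chosen local lifts by cocycles with values in $\ad_b\otimes J_{m-c}$. Map these to $J_{m-2c}=t^{m-2c}I/t^{m+1}I$. Modulo the $\CL_v$, their classes now come from a global cocycle. Correct $s'\bmod t^{m+1}I$ by this cocycle. Above $p$ the result is conjugate to $s_v$. At $v_{i,k}$ it sends $\tau_{i,k}$ to $1+(z_i+z_i')\Phi$ with $z'_i\in t^{m-2c}I$. It sends $\phi_{i,k}$ to some $\Phi'\equiv\Phi\bmod t^{m-2c}I$. Since $z_i+z_i'\in t^bI$, we have $(z_i+z_i')\Phi\equiv(z_i+z_i')\Phi'\bmod t^{m+1}I$. This proves the claim.

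Each solution factors through $\Gamma_k$. Regard the solutions of level $k-b$ as homomorphisms on $\fF$. By compactness a subsequence converges, together with the $z_i$ and the conjugating matrices. The limit is $s_\CB$.
\end{proof}

\subsection{The tangent space at the automorphic point}

Put $\mathfrak g=\ad\,s_y\otimes E$.

\begin{prop}\label{tangent}
The space $\mathcal T$ of classes in $H^1(\Gamma,\mathfrak g)$ which lie in $H^1_g(G_v,\mathfrak g)$ for all $v\mid p$ has dimension at most $dq$.
\end{prop}

\begin{proof}
We first show that the $\lambda_{\sigma_i}$ are jointly injective on $H^1(G_S,\mathfrak g(1))$. Otherwise they all kill some $\psi\in H=H^1(G_S,\ad\,s_y(1))$ which is primitive modulo torsion. The ring $\CO/t_0^b$ is free over $\fo/t^b$. So \eqref{kill} gives $t_0^c\psi\in t_0^bH$, which is absurd since $b>c$.

Let $\mathrm{Sel}=H^1_g(G_S,\mathfrak g)$, and let $\mathrm{Sel}^*\subset H^1(G_S,\mathfrak g(1))$ be the dual Selmer group. The Weil--Deligne representations of $s_y$ above $p$ are pure \cite{Ca}, so $H^1_g=H^1_f$ for $\mathfrak g$ at these places. By regularity they contribute $[K^+:\Q]\,d(d-1)/2$ to the Greenberg--Wiles formula. The real places contribute the negative of this, since the pairing is symmetric. The global $H^0$ terms vanish. Hence $\dim\mathrm{Sel}=\dim\mathrm{Sel}^*$.

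Let $\mathfrak c_i\subset\mathfrak g$ be the centralizer of $s_y(\sigma_i)$; it has dimension $d$. Since $\phi_i$ and $\tau_i$ commute, $\xi\mapsto(\xi(\tau_i))_i$ maps $\mathcal T$ to $\bigoplus\mathfrak c_i$. The kernel is $\mathrm{Sel}$. For $\xi\in\mathcal T$ and $\psi\in\mathrm{Sel}^*$ we have
\[
\textstyle\sum_i\tr\bigl(\xi(\tau_i)\psi(\sigma_i)\bigr)=0 .
\]
Indeed, scale both cocycles to be integral. Modulo $p^m$, the cocycle $\xi$ is defined on $\Gamma_k$ for large $k$. The local invariants of $\xi\cup\psi$ sum to zero, and those in $S$ vanish. Those in $Q_k$ give the displayed sum modulo $p^m$, up to sign.

Since $s_y(\sigma_i)\in\mathfrak c_i$, the first paragraph shows that these relations impose $\dim\mathrm{Sel}^*$ independent conditions on $\bigoplus\mathfrak c_i$. So $\dim\mathcal T\le\dim\mathrm{Sel}+dq-\dim\mathrm{Sel}^*=dq$.
\end{proof}

\section{Automorphic methods}

The first two subsections prove the following theorem. The third constructs the representations to which it will be applied.

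\begin{theorem}\label{rigid}
Under Assumption~\ref{ass}, the characteristic polynomials of $s_x|_{G_K}$ have coefficients in $\F$.
\end{theorem}

The conclusion says that all eigenvalues are roots of unity. So it is enough to prove it after the base change of Lemma~\ref{base}.

\subsection{Hecke algebras}

Let $\mathrm U$ be a unitary group in $d$ variables for $K/K^+$, compact at infinity and quasi-split at all finite places. We use algebraic modular forms on $\mathrm U$ of the weight of $s_y$, as in \cite[\S3.3]{CHT}. By \cite{Lab}, $s_y$ occurs at a level $U$ which is hyperspecial outside $p$. We take $U_p$ torsion-free, so that all stabilizers in $\mathrm U(K^+)$ are trivial.

For $v\in Q_k$ let $\Delta\cong\Z/p^k$ be the quotient of that order of the multiplicative group of the residue field. Let $I_1(v)$ be the kernel of the map from the Iwahori subgroup onto $\Delta^d$. Let $U_k\subset U$ have component $I_1(v)$ at each $v\in Q_k$, and put $U_0=U$.

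Eigenforms of level $U_k$ have semisimple conjugate self-dual Galois representations, unramified outside $S\cup Q_k$. These are compatible with the local Langlands correspondence at $Q_k$ and above $p$, at least up to semisimplification \cite{Gu,Ca}. Only finitely many inertial types admit $U_p$-fixed vectors. So these representations become semistable, with bounded weights, over local fields independent of $k$.

Let $\fF_K\subset\fF$ be the subgroup of index two defined by $K$. Let $P$ be the universal pseudodeformation ring of $\bar s_x|_{\fF_K}$ over $\CO$, which is Noetherian \cite{Ch}. In the module of $\CO$-valued forms of level $U_k$, take the direct summand belonging to this residual pseudocharacter, and let $M_k$ be its $\CO$-dual. The ring $P$ acts on $M_k$ through the reduced algebra $T_k$ of unramified Hecke operators. The pseudocharacter over $T_k$ factors through the image of $\fF_K$ in $\Gamma_k$.

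\begin{lemma}\label{hecke}
The group $((\Z\times\Delta)^d\rtimes S_d)^q$ acts $P$-linearly on $M_k/p^k$. For suitable generators $u_{ij}$, $\delta_{ij}$ of the factors $\Z$, $\Delta$, where $1\le i\le q$ and $1\le j\le d$, the following hold.
\begin{itemize}
\item[(i)] $M_k/p^k$ is free over $(\CO/p^k)[\Delta^{dq}]$.
\item[(ii)] Its coinvariants under $(\Delta^d\rtimes S_d)^q$ are $M_0/p^k$.
\item[(iii)] For $e,f\ge0$, the element $\tr(\phi_{i,k}^e\tau_{i,k}^f)\in T_k$ acts as $\sum_ju_{ij}^e\delta_{ij}^f$.
\end{itemize}
\end{lemma}

\begin{proof}
The Hecke algebra of $I_1(v)$ has a basis $T_w$ indexed by $(\Z\times\Delta)^d\rtimes S_d$. By \cite{Vi} it is presented by the braid relations and the relations
\[
T_s^2=\mathbf Nv+\sum_\alpha T_{h_s(\alpha)}T_s .
\]
Here $h_s$ is the coroot and $\alpha$ runs over the non-zero residue classes; note that $-1$ is trivial in $\Delta$. Each term of the sum is repeated $(\mathbf Nv-1)/p^k$ times. So $T_s^2=1$ modulo $p^k$, and the Hecke algebra becomes the group algebra. It acts on $M_k$ by transposes.

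Part (i) holds because stabilizers are trivial. For (ii), consider dually a form $F$ modulo $p^k$ fixed by $\Delta^d$ and by the $T_s$ with $s\in S_d$. It is Iwahori-invariant. For each such $s$, the form $2F=(1+T_s)F$ is invariant under the parahoric subgroup attached to $s$. These subgroups generate $U_v$. The converse holds because $\mathbf Nv\equiv1$.

For (iii), choose the square root of $\mathbf Nv$ congruent to $1$. The Bernstein elements of the Hecke algebra are then integral and reduce to the corresponding group elements. Symmetric expressions in them act on an irreducible representation by the scalars given by its semisimple parameter (cf.\ \cite[\S2.2]{ACC}). Choose $u_{ij},\delta_{ij}$ to match $\phi_{i,k},\tau_{i,k}$ under the Artin map, and apply local-global compatibility.
\end{proof}

\subsection{Taylor--Wiles systems}\label{secTW}

Let $\Lambda=\CO[[\mathbf z]]$ be a power series ring in $dq$ variables $z_{i,e}$, with $1\le i\le q$ and $0\le e<d$. Put $Z_i(X)=\sum_ez_{i,e}X^e$. Lift the $\phi_i$ and $\tau_i$ to $\fF_K$.

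\begin{prop}\label{patch}
There is a $P[[\mathbf z]]$-module $M_\infty$ with the following properties.
\begin{itemize}
\item[(i)] $M_\infty$ is finite over $\Lambda$, and $M_\infty[1/p]$ is projective over $\Lambda[1/p]$.
\item[(ii)] $M_\infty/(\mathbf z)\cong M_0$ as $P$-modules.
\item[(iii)] The elements $\tr\bigl(\phi_i^e(\tau_i-1-Z_i(\phi_i))\bigr)$, for $e\ge0$, kill $M_\infty$.
\item[(iv)] Every finite quotient of the image $T$ of $P$ in $\mathrm{End}(M_\infty)$ is a quotient of $T_k$ for infinitely many $k$.
\end{itemize}
\end{prop}

\begin{proof}
Let $A=\Lambda/\fm_\Lambda^m$. For $k$ large we have $p^kA=0$, and the operators $1+Z_i(u_{ij})$ on $M_k\otimes A$ have order dividing $p^k$. We may therefore define a new action of $\Delta^{dq}$ by letting its generators act as
\[
\delta_{ij}\,(1+Z_i(u_{ij}))^{-1}.
\]
The group $S_d^q$ permutes these operators. Modulo $(\mathbf z)$ the new action equals the old one. The module $M_k\otimes A$ is $A$-free, so by Lemma~\ref{hecke}(i) and Nakayama's lemma it is free over $A[\Delta^{dq}]$ for the new action as well. The coinvariants $M'$ of the new action are thus $A$-free.

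Let $M_{k,m}$ be the $S_d^q$-coinvariants of $M'$. By Lemma~\ref{hecke}(ii), $M_{k,m}/(\mathbf z)=M_0/\varpi^m$. In particular the size of $M_{k,m}$ is bounded independently of $k$. Multiplication by $(d!)^q$ on $M_{k,m}$ factors through the free module $M'$, by means of the norm. On $M'$ we have $\delta_{ij}=1+Z_i(u_{ij})$. So Lemma~\ref{hecke}(iii) gives the relations (iii), with $\phi_{i,k},\tau_{i,k}$ in place of $\phi_i,\tau_i$.

We have $M_{k,m+1}\otimes A=M_{k,m}$. Along a subsequence, each $M_{k,m}$ is eventually independent of $k$, together with its $P$-action, its transition map and its map to $M_0/\varpi^m$. Let $M_\infty$ be the inverse limit. It is finite over $\Lambda$ and satisfies (ii)--(iv).

Choose a surjection $\Lambda^g\to M_\infty$. Modulo each $\fm_\Lambda^m$, multiplication by $(d!)^q$ on $M_\infty$ lifts to a map into $\Lambda^g$. By compactness it lifts over $\Lambda$, which proves (i).
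\end{proof}

Let $\hat P$ be the completion of $P[1/p]$ at $s_y$. It is the universal deformation ring of $s_y|_{\fF_K}$ on Artinian local $E$-algebras \cite{Ch}. Let $R$ be its largest quotient over whose Artinian quotients the deformation factors through $\Gamma$, is conjugate self-dual with multiplier $\eps^{1-d}$, and is de Rham above $p$. The tangent space of $R$ is the space $\mathcal T$ of Proposition~\ref{tangent}.

\begin{lemma}\label{RtoT}
The completion of $T[1/p]$ at $s_y$ is a quotient of $R$.
\end{lemma}

\begin{proof}
Let $C$ be an Artinian quotient of this completion and $s_C$ the deformation over it. Let $C^\circ\subset C$ be the image of $T$, a finite $\CO$-algebra. The first two conditions defining $R$ are identities between traces, so they follow from Proposition~\ref{patch}(iv).

Let $W$ be the $C^\circ$-span of the translates of the trace function $\fF_K\to C^\circ$. It is a stable lattice in $M_d(C)\cong s_C^{\oplus d}$. Let $W_m$ be its image among the functions with values in $C^\circ/p^m$. For suitable large $k$, the module $W_m$ is a quotient of the analogous lattice formed with $T_k$, compatibly with the groups $G_v$. That lattice lies in a sum of copies of the Galois representations of eigenforms.

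The kernels of $W\to W_m$ shrink to zero. So, over a fixed extension of $K^+_v$, every finite quotient of $W$ is a quotient of a lattice in a semistable representation with weights in a fixed interval. By Liu's theorem \cite{Liu}, $W[1/p]$ is semistable over that extension.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{rigid}]
Let $s_R$ be the deformation over $R$. The matrix $s_R(\phi_i)$ has distinct eigenvalues modulo $\fm_R$, and it commutes with $s_R(\tau_i)$. Hence $s_R(\tau_i)=1+Z_i^\circ(s_R(\phi_i))$ for a unique $Z_i^\circ\in\fm_R[X]$ of degree less than $d$. The trace form on $R[s_R(\phi_i)]$ is perfect. So in $R[[\mathbf z]]$ the relations of Proposition~\ref{patch}(iii) say exactly that $Z_i=Z_i^\circ$, and the quotient by them is $R$.

Let $\hat M$ be the completion of $M_\infty[1/p]$ at the point $(s_y,\mathbf z=0)$. By Lemma~\ref{RtoT} and the previous paragraph, $P[[\mathbf z]]$ acts on $\hat M$ through $R$. The module $\hat M$ is a direct summand of $M_\infty\otimes_\Lambda E[[\mathbf z]]$, hence finite free over $E[[\mathbf z]]$. It is non-zero, since $s_y$ occurs in $M_0$. So its support in $\mathrm{Spec}\,R$ has dimension $dq$. By Proposition~\ref{tangent}, $R$ is regular of dimension $dq$ and acts faithfully on $\hat M$. Therefore the annihilator $\mathfrak n\subset P[[\mathbf z]]$ of $M_\infty$ maps to zero in $R$.

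The family $s_\CB$ of Proposition~\ref{family}, together with $Z_i(X)\mapsto z_iX$, defines a map $f:P[[\mathbf z]]\to\CB$. Let $\hat\CB$ be the completion of $\CB[1/p]$ at $y$. By the properties of $s_\CB$, the composite $P[[\mathbf z]]\to\hat\CB$ factors through $R$. As $\CB$ is a domain, it embeds in $\hat\CB$. Thus $f(\mathfrak n)=0$.

The map $x\circ f:P[[\mathbf z]]\to\fo$ kills both $\mathfrak n$ and $(\mathbf z)$. Its kernel therefore lies in the support of $M_\infty/(\mathbf z)=M_0$, which is a finite $\CO$-module. So its image is a finite subring of $\fo$, and lies in $\F$. This image contains the coefficients of all characteristic polynomials of $s_x$.
\end{proof}

\subsection{Approximation by the Dwork family}

\begin{prop}\label{dwork}
Let $F_0$ be totally real, $n\ge4$ even, and $r:G_{F_0}\to\GSp_n(\fo)$ a representation with multiplier $\eps^{1-n}$. Let $F_\infty/F_0$ be a finitely ramified Galois extension which contains $F_0(\zeta_{p^\infty})$ and has virtually pro-$p$ Galois group. Let $N\ge1$, let $k$ be large, and put $t_0=\zeta_{p^k}-1$.

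Then there are a finite totally real $F_2/F_0$, a finite unramified extension $\CO_1$ of $W(\F)[\zeta_{p^k}]$, and $r_y:G_{F_2}\to\GSp_n(\CO_1)$ such that:
\begin{itemize}
\item[(i)] $r_y$ is congruent to $r$ under the map $\fo/t^N\to\CO_1/t_0^N$;
\item[(ii)] $r_y$ belongs to a pure, symplectic, weakly compatible system with multiplier $\eps^{1-n}$ and Hodge--Tate weights $0,\dots,n-1$;
\item[(iii)] $r_y$ has finite image on inertia at all $v\nmid p$;
\item[(iv)] $G_{F_2(\zeta_{p^\infty})}$ surjects onto $\Gal(F_\infty/F_0(\zeta_{p^\infty}))$, and $r_y(G_{F_2F_\infty})$ is open in $\Sp_n(\CO_1)$.
\end{itemize}
\end{prop}

\begin{proof}
The family is of the kind used in \cite{BGHT}, except that $p^k$ divides its degree. Choose an odd $m_0>n^2$, prime to $p$ and to the primes ramified in $F_\infty/\Q$. We require that $\F\subset\F_p(\zeta_{m_0})$ and that $-1$ is not a power of $p$ modulo $m_0$. For instance, take the product of large primitive prime divisors of $p^i-1$ and $p^j-1$, with $[\F:\F_p]\mid i$ and $j$ odd. Put $m=p^km_0$ and $\CO_1=\Z_p[\zeta_m]$, with uniformizer $t_0$ and residue field $\F_1$. Put $F_1=F_0\cdot\Q(\zeta_m)^+$.

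\smallskip
\emph{The family.}
Over $T=\mathbf A^1\setminus\mu_m$ consider the hypersurfaces
\[
X_1^m+\dots+X_m^m=mz\,X_1\cdots X_m ,
\]
with their action of $\{\xi\in\mu_m^m:\prod\xi_i=1\}$. Let $\Sigma=\{\pm1,\dots,\pm n/2\}\subset\Z/m$. Let $\chi(\xi)=\prod\xi_i^{a_i}$, where the list $(a_i)$ consists of each class outside $\Sigma$ once, together with $n$ further zeros.

By \cite[Lem.~3.1, Thm.~5.3]{Ka}, the $\chi$-eigenspace in $H^{m-2}$ has rank $n$. It is the pullback under $z\mapsto z^m$ of the hypergeometric local system with characteristic polynomials $\prod_{j\in\Sigma}(X-\zeta_m^j)$ at $0$ and $(X-1)^n$ at $\infty$. Taking representatives $\langle\cdot\rangle$ in $[0,m)$, its Hodge degrees are
\[
\frac1m\sum_i\langle a_i+j\rangle-1=\frac{m-1-n}2+\#\{j'\in\Sigma:\langle j\rangle+\langle j'\rangle\ge m\}-1,\qquad j\in\Sigma .
\]
These are $n$ consecutive integers, and the same holds for all conjugates of $\chi$. Twist by $(m-1-n)/2$.

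Choose an involution $w$ of the coordinates with $a_{w(i)}=-a_i$. Twist the family by $w$ along $\Q(\zeta_m)/\Q(\zeta_m)^+$. The projector onto the eigenspace is then defined over $F_1$. The pairing $\alpha\cup w\beta$ on the eigenspace is perfect and alternating, with multiplier $\eps^{1-n}$. So the fibres satisfy (ii). A fibre is unramified at every place not dividing $m$ at which $z$ is integral and $z^m-1$ is a unit.

\smallskip
\emph{Monodromy.}
The hypergeometric group is generated by the companion matrices $A,B$ of the two polynomials, and it is symplectic \cite{BH}. The polynomials are coprime modulo $t_0$. So the reduction $\bar H$ of the group is absolutely irreducible, and the group lies in $\Sp_n(\CO_1)$.

The orders of $\bar A$ and $\bar B$ are coprime. Hence $\bar H$ is generated by the conjugates of the transvection $\bar A^{-1}\bar B$. By \cite{ZS}, it is conjugate to $\Sp_n(\F_{p^f})$ for some $f$. The characteristic polynomial of $\bar A$ shows that $p^f\Sigma=\Sigma$ modulo $m_0$. As $m_0>n^2$, this forces $p^f\equiv\pm1$, and so $p^f\equiv1$. Thus $\bar H=\Sp_n(\F_1)$.

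The element $A^{m_0}$ is trivial modulo $t_0$ but not modulo $t_0^2$. The Lie algebra $\mathfrak{sp}_n(\F_1)$ is perfect, and it is irreducible over $\F_p[\bar H]$. Taking commutators, we see that $A$ and $B$ generate a dense subgroup of $\Sp_n(\CO_1)$. The latter group is perfect, so the monodromy stays dense on the cyclic cover $z\mapsto z^m$. The arithmetic monodromy group is compact and normalizes $\Sp_n(\CO_1)$, so it lies in $\GSp_n(\CO_1)$.

\smallskip
\emph{Specialization.}
Let $T_r\to T_{F_1}$ be the finite \'etale cover of symplectic isomorphisms modulo $t_0^N$ between this local system and $r$. It is geometrically connected by the above. It has points at all real places, since the involutions of multiplier $-1$ are conjugate under $\Sp_n(\CO_1/t_0^N)$. We impose the following open conditions on points of $T_r$.
\begin{itemize}
\item At infinite places the point is real.
\item At $v\mid m_0$ it lies over a small disc around $z=0$, in a fixed Galois extension of $F_{1,v}$. By local constancy \cite{Ki1}, the local representation is then that of the Fermat fibre. This is potentially abelian, so inertia has finite image.
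\item Let $\Pi$ be the image of $\pi_1(T_r)$ in $\Gal(F_1F_\infty/F_1)\times\GSp_n(\CO_1)$. It is finitely generated and virtually pro-$p$. For each conjugacy class of the finite quotient in the Frattini argument, \v Cebotarev's theorem gives a further place $v$ and an $F_{1,v}$-point of good reduction with Frobenius in that class. We ask that our point be $F_{1,v}$-rational and close to it.
\end{itemize}
As an integral model take the normalization in $T_r$ of the line with $z^m-1$ inverted, over the ring of integers of $F_1$ with $p$ and the above finite places removed. No condition has been imposed above $p$, so this Skolem datum is incomplete. Moret-Bailly's theorem \cite[Thm.~1.3]{MB} gives an integral point over a finite extension $F_2$, all of whose conjugates satisfy the conditions.

Its fibre $r_y$ satisfies (i)--(iii). The image of $G_{F_2}$ meets every conjugacy class of the finite quotient of $\Pi$, so it is all of $\Pi$. Now (iv) follows, because $\Pi$ contains a congruence subgroup of $\Sp_n(\CO_1)$ and $\Q(\zeta_{m_0})$ is linearly disjoint from $F_\infty$.
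\end{proof}

\section{Proof of the main theorems}

\begin{proof}[Proof of Theorem~\ref{main}]
We freely replace $\F((t))$ by finite extensions until $s_x$ has been constructed. Let $\mathbf G$ be the Zariski closure of the image of $\rho'=(\Ind_{G_F}^{G_\Q}\rho)^{\rm ss}$, formed over an algebraic closure of $\F((t))$. It is reductive. By Lemma~\ref{bounded}, $\rho'$ is bounded at $p$.

Suppose first that $\mathbf G^0$ is a torus. On an open subgroup, $\rho'$ is then a sum of characters with finite image on all inertia groups. By class field theory they have finite order. So an open subgroup of $\rho(G_{F,S})$ is unipotent. It is finitely generated, nilpotent and of finite exponent, hence finite. It remains to derive a contradiction when $\mathbf G^0$ is not a torus.

\smallskip
\emph{Step 1: an orthogonal representation.}
Take an irreducible constituent of $\rho'|_{\mathbf G^0}$ of dimension greater than one. Let $V_0$ be its tensor induction to $\mathbf G$, with highest weight $\lambda$. The highest weight $\mu=\lambda-w_0\lambda$ of $V_0\otimes V_0^\vee$ is non-zero, has multiplicity one, and is fixed by $\mathbf G/\mathbf G^0$. Let $V$ be the composition factor for $\mathbf G$ which contains it.

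By Clifford theory $V|_{\mathbf G^0}$ is irreducible. By uniqueness $V$ is self-dual as a representation of $\mathbf G$. The centre of $\mathbf G^0$ acts trivially on $V$, so the invariant form is symmetric and the image of $\mathbf G^0$ is semisimple.

As a representation of $G_\Q$, $V$ is bounded at $p$, by Lemma~\ref{bounded}(c). It has a stable lattice $\mathcal V$ with $t\mathcal V^\vee\subset\mathcal V\subset\mathcal V^\vee$. After adjoining $\sqrt t$, the lattice $\mathcal V+\sqrt t\,\mathcal V^\vee$ is self-dual. We now write $V$ for this lattice, and put $n=2\,\mathrm{rank}\,V$.

\smallskip
\emph{Step 2: the representation $s_x$.}
Apply Corollary~\ref{link} to $V^{\oplus2}$ at $p$. This gives characters $\chi_1,\dots,\chi_n$ of some $G_L$. Choose a totally real $F_0$ with at least $n!$ places above $p$, all with completion $L$. Let $K$ be its compositum with an imaginary quadratic field in which $p$ splits and which ramifies at a prime unramified in $F_0$. Then $K\not\subset F_0(\zeta_{p^\infty})$.

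By Hilbert irreducibility there is an elliptic curve $\mathsf A/\Q$ such that $G_{K(\zeta_p)}$ has image $\SL_2(\F_p)$ on $\mathsf A[p]$. The image of $G_\infty$ is normal of $p$-power index, so it is still absolutely irreducible. Put
\[
r=V\otimes\mathsf A[p]\otimes\bar\eps^{\,-n/2}.
\]
This is symplectic of dimension $n$, with multiplier $\eps^{1-n}$. On an open subgroup it equals $V^{\oplus2}$.

Choose a totally real cyclic field of degree $n$ in which $p$ splits completely, and which is totally ramified at a prime where $K$ and $r$ are unramified. Let $K_1$ be its compositum with $K$. Choose an algebraic character $\theta$ of $G_{K_1}$ with $\theta\theta^\iota=\eps^{n-n^2}$ and with the following weights (see \cite[\S A.2]{BGGT}). For each $v\mid p$ of $F_0$, its weights at the $n$ places over the chosen place of $K$ are those of $\chi_1,\dots,\chi_n$, in an order depending on $v$. We label these places by $\Gal(K_1/K)$ and let all $n!$ orders occur.

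Multiply $\theta$ by $\eta/\eta^\iota$, where $\eta$ is a quadratic character ramified at exactly one place above a new, completely split prime. The conjugates of $\bar\theta$ are then distinguished by inertia at that prime. Let $\Theta=\Ind_{G_{K_1}}^{G_K}\theta$. Its natural conjugate self-duality pairing is diagonal, hence symmetric. The pairing $\langle v,r(\iota)w\rangle$ on $r$ is symmetric too. So
\[
s_x=r\otimes\bar\Theta
\]
is a polarized representation of dimension $d=n^2$.

We check that $s_x|_{G_\infty}$ is absolutely irreducible. Every open subgroup of $G_\infty$ contains the commutator subgroup of an open subgroup of $G_\Q$. So it acts absolutely irreducibly on $V$. Inertia at the two new primes acts trivially on $r$ and generates a group which is absolutely irreducible on $\bar\Theta$. Over $\F((t))$ the span of $s_x(G_\infty)$ thus contains $\mathrm{End}(V)\otimes1\otimes\mathrm{End}(\bar\Theta)$. It is everything, because $\mathsf A[p]$ is absolutely irreducible on $G_\infty$. Choose $a$ as in Assumption~\ref{ass}(a), and put $N=16a+2$.

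\smallskip
\emph{Step 3: the representation $s_y$.}
Let $F_\infty/F_0$ be the Galois extension generated by $K(\zeta_{p^\infty})$ and the fields cut out by $r$ and $\Theta$. Apply Proposition~\ref{dwork}, with $k$ so large that $t_0^{N+1}$ divides a uniformizer of the coefficient field of $\Theta$. Put $s_y=r_y\otimes\Theta$.

This belongs to a pure, totally odd, polarized weakly compatible system. It is regular, since the weights of $\Theta$ have gaps at least $n$. Over $KF_2$, conditions (a), (b) and (e) of Assumption~\ref{ass} hold by Proposition~\ref{dwork}, and so does $K\not\subset F_2(\zeta_{p^\infty})$. In particular $s_y$ is irreducible. By \cite[Thm.~2.1]{PT}, such a system becomes automorphic over a CM extension, which may be taken linearly disjoint from any given finite extension. Passing to such an extension we obtain (c), and by the Frattini argument we keep the conditions already established.

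For (d), let $\theta_1,\dots,\theta_n$ be the conjugates of $\theta$. Suppose that $\prod\theta_i^{e_i}$ has finite order on an open subgroup of $G_\infty$. Then its Hodge--Tate weight is the same at all embeddings. Since all orders of the $\chi_i$ occur, the $e_i$ are equal.

Combine this with Proposition~\ref{dwork}(iv). For every open subgroup of $G_\infty$, the Zariski closure of its image under $(r_y,\Theta)$ contains $\Sp_n\times\mathbf T$, where $\mathbf T$ is the diagonal torus of $\SL_n$. For $\sigma\in G_\infty$ the matrix $\Theta(\sigma)$ is monomial, with cycles of equal length. A general element of $\Theta(\sigma)\mathbf T$ has distinct eigenvalues, and so does its tensor product with a general element of $\Sp_n$. This proves (d).

For (f), restrict to a small open subgroup of a decomposition group above $p$. By Corollary~\ref{link}, $r$ and $\Theta$ lie on a common component $C_1$. Let $C_2$ be a component of a semistable lifting ring through $r_y$. Its closed point is the trivial representation over $\F$. The tensor product defines a semistable family over the domain $C_1\hat\otimes C_2$. This family contains $r\otimes1=s_x$ and $\Theta\otimes r_y$. The latter differs from $s_y$ by a permutation of the basis, so $s_x$ and $s_y$ are linked.

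Theorem~\ref{rigid} now shows that, on an open subgroup, $V$ has only finitely many characteristic polynomials. Then $\mathbf G^0$ acts unipotently on $V$, which contradicts $\mu\ne0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{FMthm}]
(a) Suppose the set $\mathcal S$ of such representations is infinite. Take $\CO$ large, and let $P$ now be the universal pseudodeformation ring of $\bar\rho$. Let $\CA$ be the image of $P[[G_{F,S}]]$ in $\prod_{\rho\in\mathcal S}M_n(\overline\Q_p)$. It is a quotient of the universal Cayley--Hamilton algebra, so it is finite over $P$ \cite[Prop.~3.6]{WE}.

The image of $P$ in $\CA$ has infinitely many $\overline\Q_p$-points. So it has a quotient $C$ which is an $\CO$-flat domain of dimension two. The ring $C$ is finite over a subring $\CO[[X]]$. Let $W$ be the double dual of $\CA\otimes_PC$ over $\CO[[X]]$. It is free over $\CO[[X]]$, and $G_{F,S}$ acts on it by left multiplication.

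By compactness, $\CA$ acts on any finite quotient of $W$ through its projection to finitely many factors. Such a projection is a lattice in a representation which is semistable over $L_v$, with weights in $[-h,h]$. By \cite{Liu}, every characteristic zero specialization of $W$ is therefore semistable over $L_v$ with weights in $[-h,h]$. Infinitely many specializations have the same Hodge type, and these are Zariski dense. So $W|_{G_{L_v}}$ is a point of a semistable lifting ring. By Theorem~\ref{main}, $G_{F,S}$ acts on $W/\varpi$ through a finite group.

Let $\rho_C$ be the semisimple representation over $\overline{\mathrm{Frac}\,C}$ attached to $P\to C$. Its trace vanishes on the kernel of $P[[G_{F,S}]]\to\CA$, so $\rho_C$ is a module over $\CA\otimes_PC$. Its constituents thus occur in $W\otimes_C\overline{\mathrm{Frac}\,C}$. Hence the characteristic polynomial of $\rho_C(g)$ divides, over $C$, a power of the characteristic polynomial of $g$ on $W$.

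Let $\mathfrak q$ be a minimal prime of $\varpi C$. Modulo $\mathfrak q$, the characteristic polynomials of $\rho_C$ have roots of unity as roots, so their coefficients lie in $\F$. These coefficients generate $P$ topologically. Hence $C/\mathfrak q=\F$, although this ring has dimension one. This is a contradiction.

(b) By the Hermite--Minkowski theorem there are finitely many $\bar\rho$ with values in $\GL_n(\F)$. In view of (a), it suffices to find $L_v$ over which all de Rham representations $G_{F_v}\to\GL_n(E)$ become semistable.

Regard such a representation as one of dimension $m=n[E:\Q_p]$ over $\Q_p$. It is potentially semistable. Inertia acts on $D_{\rm pst}$ through a finite group, with characteristic polynomials in $\Q_p[X]$ because it commutes with Frobenius. The eigenvalues are roots of unity of degree at most $m$ over $\Q_p$. So this group has bounded exponent, and by Burnside's theorem it has bounded order. The extension of $F_v^{\rm nr}$ which it cuts out is generated by an extension of $F_v$ of the same degree. There are finitely many such extensions, and we take $L_v$ to be their compositum.
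\end{proof}

\end{document}
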